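\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}[lem]{Remark}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{hypo}[lem]{Hypothesis}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}{\operatorname{av}}

\title{Ruelle's probability cascades in finite-dimensional spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Ising spin glasses on $\Z^d$ in which every pair of sites carries
an independent, non-discrete random coupling. The couplings may decay
arbitrarily fast. We prove that in every dimension, at every temperature and
field, and with no perturbation of the Hamiltonian, the overlaps of a Gibbs
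state drawn from a metastate are those of a (possibly trivial) Ruelle cascade.
All the overlaps are monotone functions of the splitting times of one
fragmentation process, and they determine each other. In the last section we
show that a metastate is determined by its mean, and that for Gaussian
couplings in zero field there is only one, up to spin flip.
\end{abstract}

\bigskip
\noindent{\bf A.M.S. Classification. } 82 B 44, 60 K 35, 60 G 09.

\section{Introduction}

The cascades of Ruelle \cite{Ruelle} give a precise form to the hierarchy of
states that Parisi predicted for spin glasses. Bolthausen and Sznitman
\cite{BS} showed that their genealogy is a coalescent process. Pitman
\cite{Pitman} and Basdevant \cite{Basdevant} studied it in the other direction
of time, as a fragmentation, and its dislocation measure is computed in
\cite{Basdevant}. For mean-field models the role of the cascades is now well
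understood. Panchenko \cite{Pan13} proved that the Ghirlanda-Guerra identities
\cite{GG} force ultrametricity, and hence characterize the cascades. These
identities are usually obtained from random interactions of arbitrarily high
order, present in the Hamiltonian or added to it. Aronow and Lopatto \cite{AL1}
recently removed this device for the Sherrington-Kirkpatrick model and the
other mixed even models, using the Parisi formula.

Whether the same description applies in finite dimension has long been debated.
The question is posed in terms of metastates, which are the limits in law of
finite-volume Gibbs measures introduced by Aizenman and Wehr \cite{AW} and by
Newman and Stein \cite{NS}. Arguin and Damron \cite{AD} established a form of
stochastic stability for the Edwards-Anderson model, and Contucci, Mingione and
Starr \cite{CMS} obtained ultrametricity after a perturbation. Newman, Read and
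Stein \cite{NRS} proved that the pure states of a Gibbs state are
macroscopically alike. Read \cite{Read}, building on Arguin and Aizenman
\cite{AA}, obtained Poisson-Dirichlet weights for countable decompositions, and
ultrametricity when the overlap takes finitely many values. As far as we know,
the results that reach ultrametricity all draw on interactions of arbitrarily
high order.

We show here that two-body interactions suffice. We work with the formal
Boltzmann weight
$$\exp\Big(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+h\sum_x\sigma_x\Big),
\qquad \sigma\in\{-1,1\}^{\Z^d},$$
where the $J_{xy}$ are independent and none of them has a discrete support.
This includes the power-law models of Kotliar, Anderson and Stein \cite{KAS}
with summable variances, and the Edwards-Anderson model with an arbitrarily
small tail. For every translation-invariant metastate, we prove that the site
overlap, the link overlaps and all the other local overlaps are given by one
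Ruelle cascade (Theorem \ref{main}). We also prove the overlap equivalence
discussed by Parisi and Ricci-Tersenghi \cite{PR} (Theorem \ref{equiv}), and we
identify the law of the weights of the pure states (Theorem \ref{pure}). For
Gaussian couplings in zero field, the flip-invariant metastate is unique at
every temperature (Theorem \ref{unique}). The periodic Gibbs measures then
converge in law along the whole sequence of volumes, and the parameter of the
cascade is deterministic.

The idea is that such a model already contains every many-body interaction. If
a few distant spins are detached from their neighbors and coupled to a finite
set $A$, then summing over them can produce any interaction on $A$ allowed by
the symmetry. An exact identity that holds conditionally on the couplings also
holds at these special values, and therefore extends to arbitrary local
changes of the Hamiltonian.

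The results have three limits. They do not cover models of strictly finite
range. They concern overlaps in which the volume tends to infinity before the
observation window does. Finally, they do not decide whether the cascade of a
given model is trivial: they show that its overlap structure is either trivial
or exactly that of Parisi.

Section \ref{prel} recalls the facts we need on cascades and metastates.
Section \ref{gen} proves the transfer principle just described, and Section
\ref{appl} applies it to the overlaps. Section \ref{large} is concerned with
uniqueness and with the limit of large volumes.

\section{Preliminaries}\label{prel}

\subsection{Ruelle's fragmentation and overlap arrays}

Let $(\Pi(t),t\in[0,1[)$ be Ruelle's fragmentation \cite{Basdevant,Pitman}.
This Markov process on the partitions of $\N$ starts from a single block.
Between times $t$ and $t'$, its blocks split independently according to the
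Poisson-Dirichlet law $PD(t',-t)$. The ranked frequencies of $\Pi(t)$ have law
$PD(t,0)$, and the process observed at finitely many times is a cascade in the
sense of \cite{Ruelle}. Let $\Pi(1)$ be the partition into singletons. For
$l\ne l'$, let $T_{ll'}$ be the time at which $l$ and $l'$ are separated. It is
uniform on $[0,1]$.

A \emph{Gram array} is a random symmetric positive semi-definite array
$(Q^{ll'})_{l,l'\ge1}$ with entries in $[-1,1]$, whose diagonal is a
deterministic constant.

\begin{prop}\cite{Pan13,PanBook,Pan15}\label{GG}
Let $(Q_k)_{k\ge1}$ be Gram arrays whose joint law is invariant under finite
permutations of the indices $l$. Suppose that
\begin{equation}\label{gg}
n\,\E\big(fP^{1,n+1}\big)=\E(f)\,\E\big(P^{12}\big)
+\sum_{l=2}^n\E\big(fP^{1l}\big)
\end{equation}
for all $n\ge2$, all entrywise monomials $P$ in the $Q_k$, and all monomials
$f$ in the entries with indices at most $n$. Then
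$$\big(Q_k^{ll'}\big)_{k\ge1,\,l\ne l'}\overset{law}{=}
\big(q_k(T_{ll'})\big)_{k\ge1,\,l\ne l'},$$
where $q_k$ is the quantile function of $Q_k^{12}$, and $q_k\ge0$.
\end{prop}

Let us indicate how this is assembled from the references. By approximation,
(\ref{gg}) extends to bounded measurable functions. Thus $Q=\sum_k2^{-k}Q_k$
satisfies the Ghirlanda-Guerra identities. It is therefore non-negative and
ultrametric, and its law is that of the cascade with the same one-dimensional
marginal (\cite{Pan13} and \cite[Chapter 2]{PanBook}). The synchronization
theorem of \cite{Pan15}, applied to the two arrays $2^{-k}Q_k$ and
$Q-2^{-k}Q_k$, shows that $Q_k$ is a non-negative non-decreasing function of
$Q$.

\subsection{The model}

An \emph{edge} is any pair $e=\{x,y\}$ of distinct sites of $\Z^d$. For a
finite set $B\subset\Z^d$, we write $\sigma_B=\prod_{x\in B}\sigma_x$, and
$E_B$ for the set of edges that meet $B$. We set $\Lambda_r=\{-r,\dots,r\}^d$.
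The inverse temperature is absorbed in the couplings $J=(J_e)$ and in the field
$h\in\R$.

\begin{hypo}\label{hyp}
Throughout the paper, the $J_e$ are independent, the law of $J$ is invariant
under translations, and:
\begin{itemize}
\item the numbers $v_e=\ln\max\big(\E e^{2J_e},\E e^{-2J_e}\big)$ satisfy
$\sum_{e\ni0}v_e<\infty$;
\item for every edge $e$, the support of the law of $J_e$ has an accumulation
point in $\R$.
\end{itemize}
\end{hypo}

Centered Gaussian couplings with positive summable variances satisfy this
hypothesis. So do diluted models in which the edge $\{x,y\}$ is present with a
positive probability that is summable in $y$, and then carries a standard
Gaussian coupling.

If $\mu$ is a probability on $\Omega=\{-1,1\}^{\Z^d}$ and $K$ is a function on
$\Omega$, the \emph{tilt} of $\mu$ by $K$ is
$$\mu_K(d\sigma)=\frac{e^{K(\sigma)}\mu(d\sigma)}{\mu(e^K)}.$$
For a set $D$ of edges, put $H_D=\sum_{e\in D}J_e\sigma_e$ and
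$v(D)=\sum_{e\in D}v_e$. We denote the total variation norm by $\|\cdot\|$.

\begin{lem}\label{tail}
Suppose that $v(D)<\infty$ and that the random probability $\mu$ is independent
of $(J_e)_{e\in D}$. Then $\mu_{H_D}$ is well defined and
$$\E\|\mu_{H_D}-\mu\|\le\varepsilon(D):=
2\big(e^{v(D)}-2e^{-v(D)/2}+1\big)^{1/2}.$$
\end{lem}

Proof. Fix $\sigma$ and take $D$ finite. We have $\E e^{2H_D}\le e^{v(D)}$.
Jensen's inequality gives $|\E J_e|\le v_e/2$, and then
$\E e^{H_D}\ge e^{-v(D)/2}$. Hence $\E(e^{H_D}-1)^2\le\varepsilon(D)^2/4$. For
infinite $D$, this bound shows that the series $H_D(\sigma)$ is Cauchy in
probability. Its terms are independent, so it converges almost surely, and the
bound persists by Fatou's lemma. We conclude by Fubini's theorem and the
inequality $\|\mu_K-\mu\|\le2\mu(|e^K-1|)$. $\Box$

\medskip
In particular, if $S$ is finite and the finite sets $D$ increase to $E_S$, then
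$\varepsilon(E_S\setminus D)\to0$.

\subsection{Metastates and their overlaps}

\begin{defi}\label{meta}
A \emph{metastate} is the law of a pair $(J,\Gamma)$, where $\Gamma$ is a
random probability on $\Omega$, with the following properties:
\begin{itemize}
\item it is invariant under translations;
\item for every finite $S\subset\Z^d$, one can write
$\Gamma=\Gamma^S_{H_{E_S}}$, possibly on a larger probability space. Here
$\Gamma^S$ is a random probability such that $(\Gamma^S,(J_e)_{e\notin E_S})$
is independent of $(J_e)_{e\in E_S}$. Under $\Gamma^S$, each spin $\sigma_z$,
$z\in S$, is independent of all the others and has law proportional to
$e^{h\sigma_z}$.
\end{itemize}
\end{defi}

One should think of $\Gamma^S$ as the state in which the couplings that meet
$S$ have been switched off. The second property is a form of the Gibbs and
covariance properties of \cite{AW,NS} that remains meaningful when the
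couplings are not absolutely summable.

\begin{prop}\label{exist}
Let $\Gamma_L$ be the Gibbs measure in $\Lambda_L$ with periodic boundary
conditions. Alternatively, let it be the Gibbs measure with a boundary
condition independent of $J$, the system being seen from a uniformly chosen
site of $\Lambda_L$. Then $(J,\Gamma_L)$ has limit points in law, and each of
them is a metastate.
\end{prop}

In the periodic case, the coupling between $x$ and $y$ has the law of $J_{0u}$,
where $u\in\Lambda_L$ represents $y-x$. We use the product topology for $J$ and
the weak topology for $\Gamma_L$.

\medskip
Proof. This is the argument of \cite{AW}. Tightness and the translation
invariance of the limit are clear. Define $\Gamma_L^S$ by setting to zero the
couplings that meet $S$, and take a joint limit $(J,\Gamma,\Gamma^S)$. The
independence properties pass to the limit. For finite $D\subset E_S$, Lemma
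\ref{tail} gives
$$\E\|\Gamma_L-(\Gamma_L^S)_{H_D}\|\le\varepsilon(E_S\setminus D)+o(1).$$
The map $(J,\mu)\mapsto\mu_{H_D}$ is continuous and the norm is lower
semi-continuous, so the same bound holds in the limit. Let $D$ increase to
$E_S$. $\Box$

\medskip
Given $(J,\Gamma)$, let the replicas $\sigma^1,\sigma^2,\dots$ be independent
with law $\Gamma$. From now on $\PP$ and $\E$ refer to all these variables. If
$G$ is a function of $(J,\sigma^1,\dots,\sigma^n)$, we abbreviate
$\mu^{\otimes n}(G)$ to $\mu(G)$. For bounded $G$, set
$$\av(G)=\limsup_{r\to\infty}\frac1{|\Lambda_r|}\sum_{x\in\Lambda_r}G\circ\tau_x,$$
where $\tau_x$ is the translation by $x$. By the ergodic theorem this is almost
surely a limit, and
\begin{equation}\label{erg}
\E(FG)=\E\big(F\av(G)\big)\quad\mbox{for every bounded translation-invariant }F.
\end{equation}
The \emph{overlaps} are the variables
$$Q_B^{ll'}=\av\big(\sigma_B^l\sigma_B^{l'}\big).$$
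The site overlap is $R=Q_{\{0\}}$, and the link overlaps are the $Q_e$.

When $h=0$ we must respect the symmetry $\sigma\mapsto-\sigma$. In that case we
call a finite set \emph{admissible} if its cardinality is even, and a function
of finitely many spins \emph{admissible} if it is even. When $h\ne0$, all
finite sets and all functions of finitely many spins are admissible.

\section{General theory of local tilts}\label{gen}

In this section we show that identities which hold conditionally on $J$ survive
a tilt by any admissible function. We first treat the tilts of $\Gamma^S$, and
then return to $\Gamma$.

\subsection{Auxiliary spins}

Producing many-body interactions by summing over auxiliary spins is a classical
idea; see \cite{Fisher,DC}. We need the following exact form.

\begin{lem}\label{synth}
Let $U$ be an admissible function of the spins in a finite set $A$. There exist
an integer $m$ and real numbers $c$ and $\delta_{iy}$ such that
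$$U(\sigma)=c+\sum_{i=1}^m\ln\cosh\Big(h+\sum_{y\in A}\delta_{iy}\sigma_y\Big).$$
\end{lem}

Proof. Let $f=\ln\cosh$, and let $B=\{y_1,\dots,y_k\}\subset A$ be admissible
and non-empty. The function $f(h+\sum_j\delta_j\sigma_{y_j})$ is a linear
combination of the $\sigma_{B'}$ with $B'\subset B$ admissible. Let $c(\delta)$
be the coefficient of $\sigma_B$. It is smooth, and odd in $\delta_1$. Writing
$g=f^{(k-1)}$, we have
$$\partial_2\cdots\partial_k\,c(\delta_1,0,\dots,0)
=\tfrac12\big(g(h+\delta_1)-g(h-\delta_1)\big).$$
Suppose that $c\equiv0$, so that $g$ is symmetric about $h$. If $h=0$, then $k$
is even and $g$ is odd, so $g=0$, which is false. If $h\ne0$, then $g$, being
even or odd, has period $4h$. This is also false, since $g$ is not constant and
has a finite or infinite limit at $+\infty$.

So the range of $c$ contains a neighborhood of $0$. A finite sum of such
functions therefore has any prescribed coefficient at $B$, and its other terms
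involve proper subsets of $B$. We can thus remove the coefficients of $U$ one
after the other, in decreasing order of $|B|$, until a constant is left. $\Box$

\subsection{Prescribing the couplings of finitely many sites}

Let $S$ be finite and let $U$ be a function of finitely many spins. Let $G$ be
a function of $(J,\sigma^1,\dots,\sigma^n)$, bounded by $M$, which does not
depend on $(J_e)_{e\in E_S}$. For finite $D\subset E_S$ and $\delta\in\R^D$,
set $K_\delta=\sum_{e\in D}\delta_e\sigma_e$ and
$$g_D(\delta)=\E\,\Gamma^S_{U+K_\delta+H_{E_S\setminus D}}(G).$$
Write $J_D=(J_e)_{e\in D}$. Definition \ref{meta} and Lemma \ref{tail} give
\begin{equation}\label{cond}
g_D(J_D)=\E\big(\Gamma_U(G)\;|\;J_D\big),\qquad
\big|g_D(\delta)-\E\,\Gamma^S_{U+K_\delta}(G)\big|
\le nM\varepsilon(E_S\setminus D).
\end{equation}

Let us call a function on $\R^D$ \emph{regular} if:
\begin{itemize}
\item it is bounded by $M$, and $2nM$-Lipschitz in each coordinate;
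\item as a function of any one variable $t=\tanh\delta_e$, it extends
holomorphically to the disc $|t|<1$, with modulus at most
$M(1+|t|)^n(1-|t|)^{-n}$.
\end{itemize}
The function $g_D$ is regular. Indeed, its partial derivatives are expected
covariances of $G$ with $\sum_{l\le n}\sigma_e^l$, and for any $\mu$ we have
$$\mu_{\delta_e\sigma_e}(G)=
\frac{\mu\big(G\prod_{l\le n}(1+t\sigma_e^l)\big)}{(1+t\mu(\sigma_e))^n}.$$
By the theorems of Ascoli and Montel, the regular functions form a compact set
for locally uniform convergence. Moreover, \emph{two regular functions that
agree almost surely at $J_D$ agree everywhere}. Indeed they agree on the
product of the supports by continuity. Each support has an accumulation point,
so the identity theorem extends the equality to $\R^D$, one coordinate at a
time.

\begin{lem}\label{prescribe}
Let $(J,\Gamma)$ and $(J,\Gamma')$ be two metastates. Let $G$ and $G'$ be
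bounded functions of $(J,\sigma^1,\dots,\sigma^n)$ that do not depend on
$(J_e)_{e\in E_S}$, and suppose that
\begin{equation}\label{same}
\E\big(\Gamma(G)\;|\;J\big)=\E\big(\Gamma'(G')\;|\;J\big)\quad\mbox{a.s.}
\end{equation}
Then $\E\,\Gamma^S_{K_\delta}(G)=\E\,\Gamma'^{\,S}_{K_\delta}(G')$ for every
finitely supported family $(\delta_e)_{e\in E_S}$.
\end{lem}

Proof. Take $U=0$, and let $D$ contain the support of $\delta$. The functions
$g_D$ and $g_D'$ attached to the two metastates agree almost surely at $J_D$,
hence everywhere. Let $D$ increase to $E_S$ and use (\ref{cond}). $\Box$

\subsection{The transfer principle}

\begin{defi}
A bounded measurable function of $(J,\sigma^1,\dots,\sigma^n)$ is
\emph{semi-local} if there is a finite set $A$ with the following property: for
every finite $S$ disjoint from $A$, the function is unchanged when one modifies
the spins in $S$ and the couplings in $E_S$. It is \emph{macroscopic} if one
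can take $A=\emptyset$ and it is invariant under translations.
\end{defi}

A bounded function $G$ of finitely many spins and couplings is semi-local, and
$\av(G)$ is macroscopic. Products of semi-local functions are semi-local.

Switching off the couplings of a distant site need not be a small change of
$\Gamma$, because it can alter the weights of the pure states. It is however a
small change in law.

\begin{lem}\label{far}
Let $G$ be semi-local, $U$ a function of finitely many spins, and $S$ a finite
set. Then
$$\lim_{|x|\to\infty}\E\,\Gamma^{S+x}_U(G)=\E\,\Gamma_U(G).$$
\end{lem}

Proof. Fix a finite $D\subset E_S$. For large $x$, the function $G$ does not
depend on the couplings in $E_{S+x}$. So $g_{D+x}$ is defined, and we regard it
as a regular function on $\R^D$. The variable $\E(\Gamma_U(G)\,|\,J)$ can be
approximated in $L^2$ by functions of finitely many couplings, and these are
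independent of $J_{D+x}$ for large $x$. Hence
$$g_{D+x}(J_{D+x})\longrightarrow\E\,\Gamma_U(G)\quad\mbox{in }L^2.$$
Every limit point of $g_{D+x}$ is thus a regular function equal to this
constant almost surely at $J_D$, and therefore everywhere. By compactness,
$g_{D+x}(0)\to\E\,\Gamma_U(G)$. By (\ref{cond}), $g_{D+x}(0)$ differs from
$\E\,\Gamma^{S+x}_U(G)$ by at most $nM\varepsilon(E_S\setminus D)$, uniformly
in $x$. Let $D$ increase to $E_S$. $\Box$

\begin{theo}\label{transfer}
Let $(J,\Gamma)$ and $(J,\Gamma')$ be two metastates, and let $G$ and $G'$ be
semi-local functions that satisfy (\ref{same}). Then, for every admissible
function $U$,
$$\E\,\Gamma_U(G)=\E\,\Gamma'_U(G').$$
\end{theo}

Proof. Choose a finite set $A$ that contains the sites on which $U$ depends,
and that serves in the definition of semi-locality for both $G$ and $G'$. Take
$m$ and $\delta_{iy}$ from Lemma \ref{synth}, and a set $S=\{z_1,\dots,z_m\}$
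of $m$ sites. For $x$ so large that $S+x$ is disjoint from $A$, put
$$K=\sum_{i=1}^m\sum_{y\in A}\delta_{iy}\,\sigma_{z_i+x}\,\sigma_y.$$
Summing over $\sigma_{z_i+x}$ produces the factor
$2\cosh(h+\sum_y\delta_{iy}\sigma_y)$. Hence $\Gamma^{S+x}_K$ and
$\Gamma^{S+x}_U$ have the same marginal outside $S+x$, and likewise for
$\Gamma'$. Lemma \ref{prescribe} gives
$$\E\,\Gamma^{S+x}_U(G)=\E\,\Gamma'^{\,S+x}_U(G').$$
It remains to let $|x|\to\infty$ and to apply Lemma \ref{far}. $\Box$

\begin{rem}
This proof uses the edges between $A$ and $S+x$, which is why the range must be
infinite. The typical size of their couplings plays no role.
\end{rem}

\section{Application to Ruelle's cascades}\label{appl}

In this section we fix a metastate and use Theorem \ref{transfer} with
$\Gamma'=\Gamma$. Let $\Psi$ be the countable family of the functions
$\frac12(1\pm\cos u)$ and $\frac12(1\pm\sin u)$, where $u$ is a finite rational
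linear combination of couplings. Its linear span is dense in the space of
square-integrable functions of $J$.

\subsection{The type of a Gibbs state}

The \emph{type} of the replica $l$ is the countable family
$$\omega^l=\big(\av(\psi\,\sigma_B^l):\ \psi\in\Psi,\ B\mbox{ admissible}\big).$$
It records one-replica quantities such as the energy density. The next lemma
is the single-replica equivalence of \cite{NRS}, in our setting.

\begin{lem}\label{type}
Almost surely, all the replicas have the same type.
\end{lem}

Proof. Set $F^l=\av(\psi\,\sigma_B^l)$ and $F=F^1$. The variable
$\E(\Gamma(F)\,|\,J)$ is translation invariant and $J$ is ergodic, so this
variable equals $\E F$. Theorem \ref{transfer}, with $G=\psi F$ and
$G'=\psi\,\E F$, shows that $\E\,\Gamma_{t\sigma_B}(\psi F)$ does not depend on
$t$. Differentiating at $t=0$, we get
$$\E\big(F^1\psi\,(\sigma_B^1-\sigma_B^2)\big)=0.$$
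By (\ref{erg}), $\E(F^1(F^1-F^2))=0$. By symmetry, $\E((F^1-F^2)^2)=0$. $\Box$

\medskip
We write $\omega=\omega^1$ for the common type. Given $\omega$, the replicas
are still exchangeable. We condition on $\omega$ because a mixture of
metastates is again a metastate.

\subsection{Law of the overlaps}

For $\psi\in\Psi$, we also introduce the weighted overlaps
$Q_{B,\psi}^{ll'}=\av(\psi\,\sigma_B^l\sigma_B^{l'})$. They are Gram arrays with
diagonal $\E\psi$, and $Q_{B,1}=Q_B$.

\begin{theo}\label{main}
Assume Hypothesis \ref{hyp}, and let $(J,\Gamma)$ be any metastate. For almost
every value of $\omega$, there exist non-decreasing functions $q$ and
$q_{B,\psi}$ from $[0,1]$ to $[0,1]$ such that, conditionally on $\omega$,
$$\Big(|R^{ll'}|,\ \big(Q_{B,\psi}^{ll'}\big)_{B,\psi}\Big)_{l\ne l'}
\overset{law}{=}
\Big(q(T_{ll'}),\ \big(q_{B,\psi}(T_{ll'})\big)_{B,\psi}\Big)_{l\ne l'}.$$
Here $B$ ranges over the admissible sets, $\psi$ over $\Psi$, and the $T_{ll'}$
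are the splitting times of Ruelle's fragmentation. In particular, all these
overlaps are almost surely ultrametric.
\end{theo}

Proof. Let $F$ be a macroscopic function of $n$ replicas with
$\E(F\,|\,\omega)=0$, and let $A$ be admissible. For $\psi\in\Psi$, formula
(\ref{erg}) gives
$$\E\big(F\psi\,\sigma_A^1\big)=\E\big(F\av(\psi\,\sigma_A^1)\big)=0,$$
since the average is a coordinate of $\omega$. Hence
$\E(\Gamma(F\sigma_A^1)\,|\,J)=0$. Let $\chi$ be a bounded function of finitely
many couplings. Theorem \ref{transfer}, with $G=\chi F\sigma_A^1$ and $G'=0$,
yields
$$\E\,\Gamma_{t\sigma_A}\big(\chi F\sigma_A^1\big)=0\quad\mbox{for all }t.$$
We differentiate at $t=0$. The case $A=\emptyset$ shows that $\E(\chi F)=0$, so
we obtain
\begin{equation}\label{local}
\E\Big(F\chi\Big(n\,\sigma_A^1\sigma_A^{n+1}
-\sum_{l=2}^n\sigma_A^1\sigma_A^l\Big)\Big)=0.
\end{equation}

Consider the countable family of Gram arrays made of the $Q_{B,\psi}$, with $B$
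admissible, and of the entrywise square of $R$. A monomial in these arrays has
the form $P=\prod_{i=1}^pQ_{B_i,\psi_i}$, where $\sum_i|B_i|$ is even if $h=0$.
Given sites $x_1,\dots,x_p$, let $A$ be the symmetric difference of the sets
$B_i+x_i$, and let $\chi=\prod_i\psi_i\circ\tau_{x_i}$. The set $A$ is
admissible, and
$$\chi\,\sigma_A^1\sigma_A^l=
\prod_{i=1}^p\big(\psi_i\,\sigma_{B_i}^1\sigma_{B_i}^l\big)\circ\tau_{x_i}.$$
Average (\ref{local}) over $x_1,\dots,x_p\in\Lambda_r$ and let $r\to\infty$. By
dominated convergence,
$$\E(FY)=0,\qquad\mbox{where }Y=nP^{1,n+1}-\sum_{l=2}^nP^{1l}.$$
Now take $F=g(\omega)(f-\E(f\,|\,\omega))$, where $g$ is bounded and
measurable and $f$ is a monomial in the entries with indices at most $n$. We
get $\E(fY\,|\,\omega)=\E(f\,|\,\omega)\E(Y\,|\,\omega)$, and exchangeability
gives $\E(Y\,|\,\omega)=\E(P^{12}\,|\,\omega)$. This is (\ref{gg}) under the
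conditional law. There are countably many such identities, so Proposition
\ref{GG} applies for almost every $\omega$. $\Box$

\begin{rem}
Fix $\omega$ and let $\zeta$ be the distribution function of $|R^{12}|$. Put
two replicas in the same block at level $u$ if $|R^{ll'}|>u$. By the theorem,
this family of partitions has the law of $(\Pi(\zeta(u)),u\in[0,1])$. On an
interval where $\zeta$ is smooth and strictly increasing, it is a fragmentation
without erosion whose instantaneous dislocation measure is, by
\cite{Basdevant},
$$\frac{\zeta'(u)}{\zeta(u)}\,PD\big(\zeta(u),-\zeta(u)\big).$$
\end{rem}

\subsection{Equivalence of the overlaps}

Theorem \ref{main} leaves open the possibility that one overlap is blind to a
part of the cascade that another one sees. This does not happen.

\begin{theo}\label{equiv}
Let $B$ and $B'$ be admissible and non-empty. Then $Q_{B'}^{12}$ is almost
surely a function of $Q_B^{12}$ and $\omega$. In particular, given $\omega$,
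any one link overlap determines all the $Q_{B'}$, and so does the site overlap
when $h\ne0$.
\end{theo}

Proof. The function $F=Q_{B'}^{12}-\E(Q_{B'}^{12}\,|\,Q_B^{12},\omega)$ is
macroscopic. For $\psi\in\Psi$, we have $Q_{B,\psi}+Q_{B,1-\psi}=Q_B$. By
Theorem \ref{main}, both terms are non-decreasing functions of one variable, so
$Q_{B,\psi}^{12}$ is a function of $Q_B^{12}$ and $\omega$. Therefore
$$\E\big(F\psi\,\sigma_B^1\sigma_B^2\big)=\E\big(FQ_{B,\psi}^{12}\big)=0.$$
By translation invariance, we deduce that for every $x$,
\begin{equation}\label{zero}
\E\big(\Gamma(F\sigma_{B+x}^1\sigma_{B+x}^2)\;|\;J\big)=0.
\end{equation}

We now make the spins of $B+x$ copy those of $B'$. For large $x$, consider the
admissible function
$$U_x=\sigma_{B+x}\,\sigma_{B'}-h\sum_{y\in B+x}\sigma_y.$$
Up to a relabeling of the sites it does not depend on $x$. So Lemma \ref{synth}
represents it with a number $m$ of terms that does not depend on $x$. Let $S$
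consist of $B$ and of $m$ other sites $z_1,\dots,z_m$. Define $K$ as in the
proof of Theorem \ref{transfer}, by coupling the sites $z_i+x$ to
$(B+x)\cup B'$.

Summing over the spins $\sigma_{z_i+x}$ turns $\Gamma_K^{S+x}$ into
$\Gamma_{U_x}^{S+x}$. Under this measure, given the spins outside $S+x$, the
spins of $B+x$ have weight $\exp(\sigma_{B+x}\sigma_{B'})$. The sum of these
weights is the constant $2^{|B|}\cosh1$. Thus the marginal outside $S+x$ is
that of $\Gamma^{S+x}$, and the conditional mean of $\sigma_{B+x}$ is
$\sigma_{B'}\tanh1$. By (\ref{zero}) and Lemma \ref{prescribe},
$$0=\E\,\Gamma_K^{S+x}\big(F\sigma_{B+x}^1\sigma_{B+x}^2\big)
=(\tanh1)^2\;\E\,\Gamma^{S+x}\big(F\sigma_{B'}^1\sigma_{B'}^2\big).$$
Lemma \ref{far} and formula (\ref{erg}) give $\E(FQ_{B'}^{12})=0$, that is,
$\E(F^2)=0$. $\Box$

\subsection{Weights of the pure states}

In this subsection we suppose that $\sum_{e\ni0}\E|J_e|<\infty$. Definition
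\ref{meta} then implies that $\Gamma$ is almost surely a Gibbs measure for $J$.
It is therefore a unique mixture of extremal Gibbs measures, or pure states
\cite[Chapter 7]{Georgii}. When $h=0$, we identify a pure state with its image
under $\sigma\mapsto-\sigma$.

\begin{theo}\label{pure}
There is a number $t_*=t_*(\omega)\in[0,1]$ such that, conditionally on
$\omega$:
\begin{itemize}
\item if $t_*=0$, then $\Gamma$ consists of a single pure state;
\item if $0<t_*<1$, then $\Gamma$ is a countably infinite mixture of pure
states, whose ranked weights have law $PD(t_*,0)$;
\item if $t_*=1$, then no pure state has positive weight.
\end{itemize}
\end{theo}

Proof. Let $\gamma^l$ be the limit of the Gibbs measures in $\Lambda_r$ with
boundary condition $\sigma^l$. Given $(J,\Gamma)$, the $\gamma^l$ are
independent samples from the decomposition of $\Gamma$. Given these too, the
$\sigma^l$ are independent with laws $\gamma^l$ \cite{Georgii}. Enumerate the
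admissible sets as $B_1,B_2,\dots$ and put
$$Q=\sum_k2^{-k}Q_{B_k},\qquad
s^l=\sum_k2^{-k}\av\big(\gamma^l(\sigma_{B_k})^2\big).$$

The variable $s^1$ is a translation-invariant function of $(J,\sigma^1)$, and
it is even if $h=0$. Approximate it in $L^2$ by linear combinations of the
$\psi\,\sigma_B^1$ with $B$ admissible, and take spatial averages, which
contract the $L^2$ norm. We see that $s^1$ is a function of $\omega^1$. Hence
$s^l=s(\omega)$ for every $l$.

A pure state is trivial on the tail $\sigma$-field, and $Q_B^{12}$ is a tail
function of each replica. So $Q_B^{12}$ equals its conditional mean
$\av(\gamma^1(\sigma_B)\gamma^2(\sigma_B))$. It follows that
$$2\big(s(\omega)-Q^{12}\big)=\sum_k2^{-k}
\av\Big(\big(\gamma^1(\sigma_{B_k})-\gamma^2(\sigma_{B_k})\big)^2\Big).$$
Apply (\ref{erg}) with $F$ the indicator of $\{Q^{12}=s(\omega)\}$. We find
that $Q^{12}\le s(\omega)$, with equality exactly when $\gamma^1$ and
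$\gamma^2$ agree on the admissible functions. This means that they are the same
pure state; for $h=0$, use the uniqueness of the decomposition of their
symmetrizations.

Set $t_*=\PP(Q^{12}<s(\omega)\,|\,\omega)$. By Theorem \ref{main}, the
partition of the replicas according to their pure states has the law of
$\Pi(t_*)$. By the law of large numbers, its non-zero frequencies are the
weights of the atoms of the decomposition. $\Box$

\section{Behavior of the Gibbs measures in large volumes}\label{large}

When $h=0$, we say that a metastate is \emph{flip-invariant} if $\Gamma$ is
almost surely invariant under $\sigma\mapsto-\sigma$. Averaging $\Gamma$ with
its image turns any metastate into a flip-invariant one, and does not change
the even correlations.

\subsection{A metastate is determined by its mean}

\begin{prop}\label{mean}
Consider two metastates, flip-invariant if $h=0$. If the law of $(J,\sigma^1)$
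is the same for both, then they are equal.
\end{prop}

Proof. Let $\psi\in\Psi$ and let $B_0,\dots,B_k$ be admissible. Apply Theorem
\ref{transfer} with $G=G'=\psi\,\sigma_{B_0}^1$ and
$U=\sum_{i=1}^kt_i\sigma_{B_i}$, and differentiate once in each $t_i$ at $0$.
The derivative of $\Gamma_U(\sigma_{B_0})$ is the joint cumulant of
$\sigma_{B_0},\dots,\sigma_{B_k}$ under $\Gamma$. It equals
$$(-1)^kk!\prod_{i=0}^k\Gamma(\sigma_{B_i})$$
plus a linear combination of products of at most $k$ factors
$\Gamma(\sigma_B)$, with $B$ admissible. By induction on $k$, the numbers
$\E(\psi\prod_i\Gamma(\sigma_{B_i}))$ are the same for the two metastates. If
$B$ is not admissible, then $\Gamma(\sigma_B)=0$ by flip invariance. These
moments determine the law of $(J,\Gamma)$. $\Box$

\subsection{Gaussian couplings in zero field}

\begin{theo}\label{unique}
Suppose that $h=0$ and that the couplings are centered Gaussian variables with
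positive summable variances. Then:
\begin{itemize}
\item there is exactly one flip-invariant metastate, and its type is
deterministic;
\item with periodic boundary conditions, $(J,\Gamma_L)$ converges in law to
this metastate as $L\to\infty$;
\item there is a deterministic non-decreasing function $q$ such that, for
replicas drawn from $\Gamma_L$,
$$\Big(\frac1{|\Lambda_r|}\Big|\sum_{x\in\Lambda_r}
\sigma_x^l\sigma_x^{l'}\Big|\Big)_{l\ne l'}
\longrightarrow\big(q(T_{ll'})\big)_{l\ne l'}$$
in law, when $L\to\infty$ and then $r\to\infty$.
\end{itemize}
The last two points hold, with the same limits, for the other boundary
conditions of Proposition \ref{exist}, once $\Gamma_L$ is averaged with its
image under the flip.
\end{theo}

We need one lemma about a single replica. It rests on the gauge symmetry and on
the log-concavity of the law of the couplings given the spins. Aronow and
Lopatto \cite{AL2} use these two facts together for the Sherrington-Kirkpatrick
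model.

\begin{lem}\label{conc}
Under the hypotheses of Theorem \ref{unique}, the type $\omega$ is almost
surely equal to a constant that does not depend on the metastate.
\end{lem}

Proof. Fix $\psi\in\Psi$ and an admissible set $B$, and let
$\Lambda=\Lambda_r$. Let $X$ be the sum of those translates of $\psi\,\sigma_B$
that involve only spins and couplings inside $\Lambda$. Below, $C$ does not
depend on $r$.

Let us first draw $\sigma$ from the Gibbs measure in $\Lambda$ with free
boundary conditions, and call $Z(J)$ its partition function. Set
$\tilde J_e=J_e\sigma_e$. Both $Z$ and the Gaussian density $\varphi$ of the
couplings are invariant under this change of variables. So the joint density of
$(\tilde J,\sigma)$ is
$$\varphi(\tilde J)\exp\Big(\sum_e\tilde J_e-\ln Z(\tilde J)\Big).$$
Thus $\sigma$ is uniform and independent of $\tilde J$. Since $\ln Z$ is
convex, the law of $\tilde J$ has a log-concave density with respect to the
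Gaussian law. By the Bakry-\'Emery criterion and Herbst's argument
\cite[Chapter 5]{BGL}, it satisfies the Gaussian concentration inequality for
Lipschitz functions.

For fixed $\sigma$, the variable $X$ is a $C|\Lambda|^{1/2}$-Lipschitz function
of $\tilde J$. For fixed $\tilde J$, it changes by at most $C$ when one spin is
flipped. We apply Gaussian concentration given $\sigma$, and the bounded
differences inequality to $\E(X\,|\,\sigma)$. With $a_r$ the mean of $X$ in
this free system, we get
\begin{equation}\label{free}
\E_{\rm free}\,e^{\lambda|X-a_r|}\le2e^{C\lambda^2|\Lambda|}
\quad\mbox{for all }\lambda>0.
\end{equation}

Now take any metastate and use Definition \ref{meta} with $S=\Lambda$. We can
write $\Gamma=\mu_K$, where the marginal of $\mu$ in $\Lambda$ is the free
Gibbs measure, and $K$ is the sum of $J_e\sigma_e$ over the edges with exactly
one end in $\Lambda$. The couplings in $K$ are independent of $\mu$ and of the
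couplings inside $\Lambda$. For each $\sigma$, the variable $K(\sigma)$ is a
centered Gaussian whose variance $b_r$ is $o(|\Lambda|)$, because the variances
are summable. By Jensen's inequality, $\E\ln\mu(e^K)\ge0$. Using Jensen's
inequality again, and (\ref{free}),
\begin{eqnarray*}
\lambda\,\E\,\Gamma(|X-a_r|)&\le&
\E\ln\mu\big(e^{\lambda|X-a_r|+K}\big)-\E\ln\mu\big(e^K\big)\\
&\le&\ln2+C\lambda^2|\Lambda|+b_r/2.
\end{eqnarray*}
Divide by $\lambda|\Lambda|$, let $r\to\infty$ and then $\lambda\to0$. Since
$X/|\Lambda|$ converges almost surely to $\av(\psi\,\sigma_B)$, this average
equals $\lim a_r/|\Lambda_r|$. $\Box$

\medskip
Proof of Theorem \ref{unique}. By Lemma \ref{conc} and formula (\ref{erg}), the
numbers $\E(\psi\,\sigma_B^1)$ with $B$ admissible are the same for all
metastates. For a flip-invariant metastate they determine the law of
$(J,\sigma^1)$, so uniqueness follows from Proposition \ref{mean}. Existence
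and convergence then follow from Proposition \ref{exist}. The overlaps in a
fixed window depend on finitely many spins, so their law converges as
$L\to\infty$. As $r\to\infty$, they tend almost surely to the $R^{ll'}$, and
Theorem \ref{main} applies with a deterministic $\omega$. $\Box$

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness
on first-order phase transitions. {\em Comm. Math. Phys.}, 130, 1990.

\bibitem{AA} L.-P. Arguin and M. Aizenman. On the structure of quasi-stationary
competing particle systems. {\em Ann. Probab.}, 37, 2009.

\bibitem{AD} L.-P. Arguin and M. Damron. Short-range spin glasses and random
overlap structures. {\em J. Stat. Phys.}, 143, 2011.

\bibitem{AL1} P. M. Aronow and P. Lopatto. Overlap structure of mixed even
$p$-spin models. arXiv:2609.17442, 2026.

\bibitem{AL2} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and
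fluctuations in the Sherrington-Kirkpatrick model. arXiv:2609.09103, 2026.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. {\em Analysis and geometry of
Markov diffusion operators}. Springer, 2014.

\bibitem{Basdevant} A.-L. Basdevant. Ruelle's probability cascades seen as a
fragmentation process. arXiv:math/0501088, 2005.

\bibitem{BS} E. Bolthausen and A.-S. Sznitman. On Ruelle's probability cascades
and an abstract cavity method. {\em Comm. Math. Phys.}, 197, 1998.

\bibitem{CMS} P. Contucci, E. Mingione and S. Starr. Factorization properties
in $d$-dimensional spin glasses. Rigorous results and some perspectives.
{\em J. Stat. Phys.}, 151, 2013.

\bibitem{DC} G. De las Cuevas and T. S. Cubitt. Simple universal models capture
all classical spin physics. {\em Science}, 351, 2016.

\bibitem{Fisher} M. E. Fisher. Transformations of Ising models.
{\em Phys. Rev.}, 113, 1959.

\bibitem{Georgii} H.-O. Georgii. {\em Gibbs measures and phase transitions}.
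De Gruyter, 1988.

\bibitem{GG} S. Ghirlanda and F. Guerra. General properties of overlap
probability distributions in disordered spin systems. Towards Parisi
ultrametricity. {\em J. Phys. A}, 31, 1998.

\bibitem{KAS} G. Kotliar, P. W. Anderson and D. L. Stein. One-dimensional
spin-glass model with long-range random interactions. {\em Phys. Rev. B}, 27,
1983.

\bibitem{NRS} C. M. Newman, N. Read and D. L. Stein. Proof of single-replica
equivalence in short-range spin glasses. {\em Phys. Rev. Lett.}, 130, 2023.

\bibitem{NS} C. M. Newman and D. L. Stein. Metastate approach to thermodynamic
chaos. {\em Phys. Rev. E}, 55, 1997.

\bibitem{Pan13} D. Panchenko. The Parisi ultrametricity conjecture.
{\em Ann. of Math.}, 177, 2013.

\bibitem{PanBook} D. Panchenko. {\em The Sherrington-Kirkpatrick model}.
Springer, 2013.

\bibitem{Pan15} D. Panchenko. The free energy in a multi-species
Sherrington-Kirkpatrick model. {\em Ann. Probab.}, 43, 2015.

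\bibitem{PR} G. Parisi and F. Ricci-Tersenghi. On the origin of ultrametricity.
{\em J. Phys. A}, 33, 2000.

\bibitem{Pitman} J. Pitman. Coalescents with multiple collisions.
{\em Ann. Probab.}, 27, 1999.

\bibitem{Read} N. Read. Structural analysis of Gibbs states and metastates in
short-range classical spin glasses. Preprint, 2024.

\bibitem{Ruelle} D. Ruelle. A mathematical reformulation of Derrida's REM and
GREM. {\em Comm. Math. Phys.}, 108, 1987.

\end{thebibliography}

\end{document}
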